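\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textsc{Step #1.}}
\newcommand{\case}[1]{\par\smallskip\noindent\textit{#1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Logarithmically many concurrent normals]{Convex bodies with logarithmically many concurrent normals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Concurrent normals, normal cone, support function, critical point}
\subjclass[2020]{Primary: 52A20; secondary: 53A07, 58K05}

\begin{abstract}
The concurrent normals conjecture asserts that every convex body in $\R^n$ has an interior point lying on at least $2n$ normals. For every $n\ge2$ we construct a convex body of class $C^2_+$ such that no point of $\R^n$ lies on more than
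$$C\log n$$
normals, where $C$ is an absolute constant. The proof shows that the dimension can be doubled at the cost of an additive constant.
\end{abstract}
\maketitle

\section{Introduction and statement of the result}

\subsection{Normals of convex bodies}
A \emph{normal} of a convex body $K\subset\R^n$ at a boundary point $p$ is a line through $p$ orthogonal to a supporting hyperplane at $p$. Normals at different boundary points are counted separately.

Let $P$ be a polytope with normal cones $N(P,F)$. The set $F-N(P,F)$ is the union of the inner normal rays starting in the face $F$. Hug and Kabluchko \cite{HK} proved that $\sum_F(-1)^{\dim F}\mathbf 1_{F-N(P,F)}=1$ everywhere. So the number of inner normals through a point, counted with signs, depends neither on the point nor on the polytope. We are concerned with the count without signs.

If $K$ is of class $C^2_+$ and has support function $h_K$, then the normals through $x$ correspond to the critical points of
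$$u\mapsto h_K(u)-\langle x,u\rangle,\qquad u\in\Sp^{n-1}.$$
Every $C^2$ function on $\Sp^{n-1}$ becomes the support function of such a body after a large constant is added; see \cite[\S2.5]{S}.

\subsection{Statement of the result}
The centre of an ellipsoid with distinct axes lies on $2n$ normals. The concurrent normals conjecture \cite[Problem A3]{CFG} states that every convex body in $\R^n$ has an interior point on at least that many.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $n\ge2$ there is a convex body $K\subset\R^n$ of class $C^2_+$ such that every point of $\R^n$ lies on at most $C\log n$ normals of $K$.
\end{theorem}

In particular, the conjecture is false in all sufficiently large dimensions. The bound holds at every point, including exterior points and points of the caustic.

\subsection{Comments}
The conjecture is classical for $n=2$. It was proved by Heil \cite{H1,H2} for $n=3$, and by Pardon \cite{P} for $n=4$ and boundaries of class $C^{1,1}$. Points on six normals are studied in \cite{MM,GP}, and a symplectic interpretation is given in \cite{DE}. Polytopes behave differently from the bodies of Theorem~\ref{main}: lower bounds larger than $2n$ are proved for them in \cite{NPS,NP}. We know of no published example with fewer than $2n$ concurrent normals.

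We do not compute $C$, and our bodies are not of class $C^\infty$. We also do not decide whether $\log n$ can be replaced by a constant.

Here is the idea of the proof. Suppose that a function depends on a block $w$ of coordinates only through $|w|$. Then some of its linear perturbations have a whole sphere of critical points. Adding a small copy of an example in the variable $w$ replaces this sphere by at most $N$ points, where $N$ is the bound for that example. With two blocks one expects both spheres to be critical for the same $x$, which gives $2N$.

We avoid this by letting one of the blocks change its eigenvalue one coordinate at a time. Then at most one sphere is critical for each $x$, and we get $N+C$. Since the size of the block now varies, examples in consecutive dimensions have to be connected through functions with few critical points. This is the statement that we prove by induction.

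Perturbing critical manifolds and eliminating nondegenerate variables are the standard Morse--Bott and Lyapunov--Schmidt techniques. The genericity argument in Step~3 is an equivariant form of an argument of Tougeron \cite{T}.

\subsection{Notation}
The letter $C$ denotes absolute constants. A \emph{bounded number}, or a \emph{bounded multiplicity}, is one that is at most $C$. Constants implied by $O(\cdot)$ may depend on the objects fixed earlier. Functions on a sphere are extended homogeneously of degree four, unless a formula gives another extension.

Let $\beta=0$ on $(-\infty,0]$, $\beta=1$ on $[1,\infty)$, and $\beta(t)=e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$ in between. Then $\beta^{(j)}=O(\beta^{2/3})$ for all $j$, and $1-\beta(t)=\beta(1-t)$.

The \emph{multiplicity} of a zero of a smooth map $\R^k\to\R^k$ is the dimension of its local algebra. We use two known facts.
\begin{itemize}
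\item Near a zero of multiplicity $\mu<\infty$, every sufficiently $C^\infty$-close map has at most $\mu$ zeros, each of multiplicity at most $\mu$. Having multiplicity greater than $\mu$ is an algebraic condition on the $\mu$-jet. See \cite[\S5]{AGV} and \cite[VII.2]{GG}.
\item There is an o-minimal structure containing $\exp$ and the iterated primitives of $\beta$ \cite{Sp}. In a family of sets definable in it, the number of isolated points is uniformly bounded \cite[Ch.~3]{D}.
\end{itemize}

\section{Proof of Theorem~\ref{main}}

\step{0}
We first formulate the induction hypothesis. A \emph{path} is a $C^2$ function $\Phi(w,\theta)$ of $w\in\Sp^{d-1}$ and of a parameter $\theta$ in a compact interval $I$, defined also for $\theta$ near $I$. A single function is regarded as a constant path. A set of paths that is bounded in $C^2$ is called \emph{$N$-stable} if it has the following two properties.

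\begin{itemize}
\item[(S1)] There is $t_0>0$ as follows. For $|\xi|=1$ and $|t|\le t_0$, let $W$ be the solution near $\xi$ of $W=\xi+t\nabla\Phi(W,\theta)$. Then $|W|^2$, $\Phi(W,\theta)$ and $(\partial_\theta\Phi)(W,\theta)$ are smooth in $(t,\theta)$, and each derivative is bounded uniformly in $\xi$ and $\Phi$.
\item[(S2)] Let $\Phi_\nu$ belong to the set, let $\theta_\nu\in I$, let $\xi_\nu$ be a bounded sequence, and let $E_\nu\colon\R^6\to\R^3$ tend to $0$ uniformly with all derivatives. Then for large $\nu$ there are at most $N$ solutions $(w,a,\theta,\tau)$ of
\begin{equation}\label{stab}
\begin{gathered}
a\nabla\Phi_\nu(w,\theta)-\tau w=\xi_\nu,\\
(a,\theta,|w|^2)=(1,\theta_\nu,1)+E_\nu(a,\theta,\tau,|w|^2,\Phi_\nu,\partial_\theta\Phi_\nu).
\end{gathered}
\end{equation}
\end{itemize}

Property (S1) is a substitute for smoothness. For $E_\nu=0$, property (S2) says that each $\Phi(\cdot,\theta)-\langle\xi,\cdot\rangle$ has at most $N$ critical points on the sphere. Stability is preserved by smooth reparametrization and by multiplication with a nowhere vanishing smooth function of $\theta$. In particular, stable paths can be concatenated.

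The \emph{suspension} of a function $\Phi(w')$ is
$$\Sigma\Phi(w',z)=-\tfrac12(|w'|^2+z^2)z^2+\Phi(w').$$
A \emph{tower of height $m$ and order $N$} consists of functions $\Phi_j$ on $\Sp^{j-1}$ for $1\le j\le m$, together with $\Phi_0=0$, such that for each $j\ge1$:
\begin{itemize}
\item $\Phi_j$ is joined to $\Sigma\Phi_{j-1}$ by an $N$-stable path;
\item the path $\vartheta\mapsto\Sigma(\vartheta\Phi_{j-1})$ is $N$-stable on every compact subinterval of $(0,2]$.
\end{itemize}

\begin{claim}[Doubling]\label{claim}
If there is a tower of height $m$ and order $N$, then there is a tower of height at least $2m$ and order $N+C$.
\end{claim}

There is a tower of height $1$ and order $2$. Hence Claim~\ref{claim} gives a tower of height $n$ and order $C\log n$. Adding a large constant to $\Phi_n$ proves Theorem~\ref{main}.

Steps 1--3 show how to break the symmetry of a function with blocks. Step~4 deforms such a function into a suspension. Steps 5 and 6 contain the main construction, and Step~7 proves the claim.

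\step{1}
We study systems whose unknowns are \emph{scalars} $q\in\R^k$ and vectors $w^1,\dots,w^J$, called \emph{blocks}:
\begin{equation}\label{sys}
a_i(q)\nabla\Psi_i(w^i,q)-\tau_i(q)w^i=\xi_i,\qquad
F\bigl(q,(|w^i|^2,\mathbf o_i)_{i\le J}\bigr)=0.
\end{equation}
Here $\mathbf o_i=(\Psi_i,D_q\Psi_i)$, the functions $a_i>0$ and $\tau_i$ are smooth, and $F$ is smooth with values in $\R^k$. Each $\Psi_i$ has one of the forms
$$\delta\,\Phi(w,\theta(q))\qquad\text{or}\qquad
\pm\bigl(\delta\,\Sigma\Phi(w)-\tfrac12\kappa(q)z^2\bigr),\quad w=(w',z),$$
where $\delta\ge0$, $\theta(q)$ is smooth, and $\Phi$ belongs to an $N$-stable set. We call the block \emph{ordinary} or \emph{splitting}, respectively. In the second case we require that $\kappa\ge0$ is smooth with $D^j\kappa=O(\kappa^{2/3})$ for all $j$, and that the paths $\Sigma(\vartheta\Phi)$ are $N$-stable as in a tower.

Let $\delta=0$. At a solution with $\kappa>0$ we count $z$ as a scalar and $w'$ as the block. At a solution with $\kappa=0$ the term $\kappa z^2$ is flat, and we ignore it in the following definitions.

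A nonempty block is \emph{resonant} if $\tau_i=0$. It can then be rotated freely, so the solutions form \emph{orbits}. The \emph{multiplicity} of an orbit is computed after replacing each $w^i$ by a real variable and $\xi_i$ by $|\xi_i|$.

Suppose that exactly one block $w$ is resonant, with coefficient $\tau$. Substitute $w^i=-\xi_i/\tau_i$ for the other blocks, and put $s=|w|^2$. The resonance is \emph{regular} if $(q,s)\mapsto(F,\tau)$ has invertible derivative. We allow $s=0$.

\begin{lemma}\label{local}
Consider a sequence of systems \eqref{sys} in which $\delta\to0$, the vectors $\xi_i$ converge, and the smooth data converge in $C^\infty$, with uniform bounds for $\kappa$. Fix an orbit of the limit system that has multiplicity $\mu<\infty$ and is nonresonant or regular. Near this orbit the following holds eventually.
\begin{itemize}
\item[(a)] If $\delta>0$, there are at most $\mu$ solutions in the nonresonant case, and at most $N+C(\mu)$ in the resonant case.
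\item[(b)] If $\delta=0$, all multiplicities are at most $\mu+4$.
\item[(c)] If $\delta=0$, there is at most one resonant orbit, and it is regular. This also holds for $\mu=\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
\case{Nonresonant blocks}
If such a block is splitting, we count $z$ as a scalar, so we may assume that it is ordinary. Its equation has the unique bounded solution $w=|\xi/\tau|\,W$. Here $W$ is as in (S1), for the unit vector in the direction of $-\xi/\tau$ and for $t=\delta a|\xi|^2/\tau^3$. Thus $|w|^2-|\xi|^2/\tau^2$ and $\mathbf o$ tend to $0$ in $C^\infty$ as functions of $q$. This eliminates all nonresonant blocks and settles the nonresonant case.

\case{Scales}
Now let $w$ be the resonant block, and put $\kappa=0$ if it is ordinary. By regularity, the remaining scalar equations can be solved in the form $(q,s)=\mathcal G_\nu(\tau,\mathbf o)$, where $\mathcal G_\nu$ converges in $C^\infty$. Let $R_\nu(\tau)$ be the $s$-component of $\mathcal G_\nu(\tau,0)$, and let $q_\nu$ be the $q$-component of $\mathcal G_\nu(0,0)$. The limit system reduces to $\tau w=0$, $w^2=R(\tau)$. Hence $R^{(j)}(0)\neq0$ for some $j\le\mu$.

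Choose a fixed number of distinct solutions for each $\nu$, all approaching the orbit. We pass to subsequences so that all ratios below converge in $[0,\infty]$. For each solution put
$$\alpha=\kappa+\delta s,\qquad \sigma=|\tau|+\alpha.$$
If $\sigma=0$, then $\mathbf o=0$, which determines $(q,s)$. For $\delta>0$ this gives at most one solution. For $\delta=0$ it gives one orbit, of multiplicity at most $\mu$. So assume $\sigma>0$.

Since $\mathbf o=O(\sigma^{2/3}s)$, we have $q=q_\nu+O(\sigma^{2/3})$ and $s=R_\nu(\tau)(1+o(1))$. The function $\kappa^{1/3}$ is Lipschitz, so
\begin{equation}\label{freeze}
\kappa=\kappa(q_\nu)+o(\sigma),\qquad \delta s=\delta R_\nu(0)+o(\sigma).
\end{equation}
Divide the solutions into classes with comparable $\sigma$. Call a solution \emph{outer} if $\alpha/\sigma\to0$, and \emph{inner} otherwise. By \eqref{freeze}, the inner solutions form a single class.

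Fix a class and one of its scales $\sigma$. Put
$$M=\max_{j\le\mu}|R_\nu^{(j)}(0)|\sigma^j,\qquad \tau=\sigma t,\qquad w=\sqrt M\,W,\qquad q=q_\nu+\sqrt\sigma\,Q.$$
By Taylor's formula, $R_\nu(\sigma t)/M$ converges locally in $C^\infty$ to a nonzero polynomial $\pi(t)$ of degree at most $\mu$. The solutions of the class stay bounded, and $\delta M=O(\sigma)$ by \eqref{freeze}. The bounds on $D^j\kappa$ show that $\kappa/\sigma$ converges in $C^\infty$, as a function of $Q$, to a constant. The system becomes
\begin{equation}\label{resc}
\frac{a}{\sigma\sqrt M}\nabla\Psi(\sqrt M\,W,q)-tW=\tilde\xi,\qquad |W|^2=\pi(t)+o(1),\qquad Q=o(1).
\end{equation}
Here $\tilde\xi=\xi/(\sigma\sqrt M)$ converges. The errors are $C^\infty$-small functions of $t$, $Q$, $|W|^2$, the values of $\Phi$ and $\partial_\theta\Phi$, and also $Z^2$ if $W=(W',Z)$ is splitting.

\case{Outer classes}
Here $\delta M/\sigma\to0$ and $\kappa/\sigma\to0$. The limit of \eqref{resc} is $-tW=\tilde\xi$, $|W|^2=\pi(t)$, and our solutions have $t\ne0$. By the nonresonant case, the class has at most $\mu+2$ members.

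If $\lim\tilde\xi\neq0$, then $\sigma^2M$ is comparable to $|\xi|^2$. This happens for at most one class, because $M$ is nondecreasing in $\sigma$. If $\lim\tilde\xi=0$, then $\pi$ has a nonzero root and hence at least two monomials. A given pair of monomials occurs for at most one class. So there are at most $C(\mu)$ outer solutions.

\case{The inner class}
First suppose that $\delta M/\sigma\to c>0$, as is always the case for an ordinary block. Then $M/\sigma\to\infty$, so $\pi=1$. For an ordinary block, \eqref{resc} is of the form \eqref{stab} and has at most $N$ solutions.

For a splitting block, up to sign and a multiple of $W$, the first term of \eqref{resc} is
$$a\bigl(c_\nu\nabla\Phi(W'),\,-(c_\nu|W|^2+\kappa/\sigma)Z\bigr),\qquad c_\nu=\delta M/\sigma.$$
Up to another multiple of $W$, this is a positive multiple of $\nabla\Sigma(\vartheta\Phi)(W)$, with $\vartheta=c_\nu|W|^2/(c_\nu|W|^2+\kappa/\sigma)$. Moreover, $Z^2$ and $\Phi(W')$ are smooth functions of $\vartheta$, $|W|^2$, $\Sigma(\vartheta\Phi)$ and $\partial_\vartheta\Sigma(\vartheta\Phi)$. We obtain \eqref{stab} for the path $\Sigma(\vartheta\Phi)$, and again at most $N$ solutions.

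Now suppose that $\delta M/\sigma\to0$. Count $Z$ as a scalar. The limit system is
$$-tW'=\xi',\qquad -(t+c')Z=\xi'',\qquad |W'|^2+Z^2=\pi(t),$$
with $c'\neq0$. Its total multiplicity is at most $\mu+4$. It has at most one resonant orbit, at $t=0$, and this is regular. The cases already proved give at most $N+C(\mu)$ solutions. This proves (a). The same limit systems prove (b).

\case{Proof of \textup{(c)}}
For an ordinary block this is the implicit function theorem. For a splitting block put $\tau=0$. The derivatives of $\kappa$ are small near the orbit, so the equation $(q,s)=\mathcal G_\nu(0,\mathbf o)$ determines $q=q(z)$.

If $\kappa(q_\nu)=0$, then $q(z)=q_\nu$, and the only resonance is a regular one of the whole block. Otherwise $\kappa(q(z))>0$ for all $z$, and $q'(z)=O(\kappa^{2/3})$. The remaining equation prescribes $a\kappa z$, whose derivative in $z$ is $a\kappa+O(\kappa^{4/3})>0$.
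\end{proof}

\step{2}
A \emph{design} is a smooth function $P$ on a sphere or a ball, possibly depending on $\theta\in I$, with the following structure. Near each point, at most four disjoint groups of coordinates are marked as blocks, and $P$ depends on each of them only through its squared norm. The blocks are locally constant, except along \emph{splitting sets} $\{p=0\}$. Near such a set,
$$P=P_0\mp\tfrac12\kappa z^2,\qquad \kappa=p_1\beta(p).$$
Here $z$ is a coordinate of a block $w=(w',z)$, and the smooth functions $P_0$, $p$ and $p_1>0$ depend on $w$ only through $|w|^2$. The block is $w$ for $p\le0$ and $w'$ for $p>0$. At most two splitting sets meet, and they then belong to different blocks.

The equations for the critical points of $P-\langle x,\cdot\rangle$ on the sphere have the form \eqref{sys} with $\delta=0$. We call $P$ \emph{admissible} if the following two conditions hold.
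\begin{itemize}
\item[(A1)] For each $(\theta,x)$ there is at most one resonant critical orbit, and it is regular.
\item[(A2)] The domain is covered by finitely many closed \emph{cells} with bounded overlap. Near each cell, $P$ as a function of the scalars and the squared block norms belongs to a definable family that is independent of the dimension. For each $(\theta,x)$ the critical points meet a bounded number of cells.
\end{itemize}
An admissible design is \emph{generic} if all multiplicities are bounded. By (A2) and o-minimality, it then has a bounded number of critical orbits for each $(\theta,x)$.

A \emph{filling} of $P$ attaches to each block $w$ a term $\Phi(w,\theta_w)$. Here $\Phi$ is a stable path, and $\theta_w$ is a smooth function with the symmetries of the design. Near a splitting set the term must be $\pm\Sigma\Phi_j(w)$, where $\Phi_j$ is a member of a tower below its top and the sign is as in Step~1. Further into the region $p>0$, the polynomial part $|w|^2z^2$ is cut off smoothly, which leaves $\pm\Phi_j(w')$. We write $P_\delta$ for $P$ plus $\delta$ times the sum of these terms.

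\begin{lemma}\label{fill}
Let $P$ be a generic design on a sphere, filled with paths from $N$-stable sets and towers of order $N$. Then the set of all $P_\delta$ with $0<\delta\le\delta_0$ is $(N+C)$-stable for some $\delta_0>0$.
\end{lemma}

\begin{proof}
Include the squared block norms and the coefficients $\tau_i$ among the scalars. Then \eqref{stab} for $P_\delta$ is locally of the form \eqref{sys}.

If $|\xi|$ is large in terms of the $C^2$ norm of $P$, there are two solutions. For the remaining $\xi$, consider sequences with $\delta\to0$ and $E_\nu\to0$. The solutions accumulate on the critical orbits of one function $P(\cdot,\theta)-\langle x,\cdot\rangle$. By (A1) and Lemma~\ref{local}(a), there are eventually at most $N+C$ of them. This bound therefore holds for all $\delta\le\delta_0$ and all $E$ in a fixed neighbourhood of $0$, which gives (S2).

The equation in (S1) is a system of the same kind, close to $W=\xi$, in which no block is resonant. Eliminating the blocks as in Lemma~\ref{local} and applying the implicit function theorem gives (S1).
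\end{proof}

\step{3}
We show that genericity can always be arranged.

\begin{lemma}\label{gen}
Every admissible design $P$ on a sphere has arbitrarily small generic perturbations $P^*$, joined to $P$ through admissible designs. If the multiplicities are already bounded on a closed set given by a bounded number of definable inequalities, we may take $P^*=P$ on that set.
\end{lemma}

\begin{proof}
Replace each block by a real variable. On each cell we get a function of a bounded number $D$ of variables that is even in the block variables. At a critical point, the germ of $P-\langle x,\cdot\rangle$ is even in those block variables that vanish there.

Fix the set of these variables. Let $B_k$ be the algebraic set of $(k+1)$-jets of critical germs that have this symmetry and multiplicity greater than $k$. For $k'>k$, the set $B_{k'}$ lies over $B_k$. Every jet has an extension of finite multiplicity, obtained by adding $\sum u_i^{2k+2}$ to its Taylor polynomial. So for large $k'$, the set $B_{k'}$ does not contain the full preimage of any irreducible component of $B_k$. Hence $\operatorname{codim}B_k\to\infty$. Fix $k$ with $\operatorname{codim}B_k>2D+2$.

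On each cell, add a cutoff function times a polynomial of degree at most $k+1$ in the scalars and the squared block norms. By transversality, for almost all coefficients no jet lies in $B_k$ at a point where a cutoff is positive.

To preserve the form of $P$ at the splitting sets, we do this in three rounds. We first perturb near the intersections of two splitting sets, then near the remaining parts of the splitting sets, and then elsewhere. Near a splitting set we use the norm of the unsplit block. By Lemma~\ref{local}(b) and compactness, after each round the multiplicities are bounded in a neighbourhood of the part already treated. So the next round can be supported away from that part. The same applies to the prescribed closed set.

If each round is small enough, (A1) persists by Lemma~\ref{local}(c), and (A2) persists by compactness. Switching off the rounds in reverse order joins $P^*$ to $P$.
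\end{proof}

We call $P^*$ a \emph{generic version} of $P$. No design will be perturbed more than a bounded number of times, so all constants stay absolute. Lemmas \ref{fill} and \ref{gen} have the following consequence. If two filled designs are joined by a filled admissible family, then for small $\delta$ the fillings of their generic versions are joined by an $(N+C)$-stable path.

\step{4}
Let $G$ be a design on the unit ball of $\R^d$. We consider the equation
\begin{equation}\label{lag}
\nabla G(w)-Tw=x
\end{equation}
together with a \emph{side condition}. This is a relation between $\rho=|w|$ and $T$ with two properties.
\begin{itemize}
\item[(Z1)] For $T\ge0$ it reads $\rho^2=\varrho(T)$, where $\varrho$ is smooth and nondecreasing on an interval, and $(T+\frac1{10})\varrho'(T)\ge1$ wherever $\varrho<\frac14$.
\item[(Z2)] For $\rho<\frac12$ and $|T|\ge1000$, it confines $|T|$ to two intervals of the form $[T_0,2T_0]$.
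\end{itemize}
An example is $\rho=\rho_0$ with $\frac12\le\rho_0\le1$. We call $G$ \emph{good} if the solutions of \eqref{lag} satisfy (A1) and (A2) for every side condition, and every segment $[w/2,w]$ meets a bounded number of cells.

Side conditions arise as follows. Let $0<\lambda\le1$, and let $\psi$ be even with $\psi''<0$. Suppose that $|\psi''(z)|\le\eps/10$ whenever $1-z^2\le\lambda^2/4$. Consider $\psi(z)+\eps\lambda^4G(w/\lambda)$ on the part $|w|\le\lambda$ of $\Sp^d$, and write the Lagrange multiplier as $\eps\lambda^2T$. The $z$-equation is $\psi'(z)-\eps\lambda^2Tz=x_z$. With $\rho=|w|/\lambda$ it gives, for $T\ge0$,
$$\frac{d\rho^2}{dT}=\frac{2\eps z^2}{|\psi''(z)|+\eps\lambda^2T}.$$
This implies (Z1). On each of the two caps $\rho<\frac12$, we have $z^2\ge\frac34$ and $Tz$ varies by less than $1$. This implies (Z2).

\begin{lemma}\label{pinch}
Let $G$ be good and filled from a tower of order $N$. Let $G^*$ and $P^*$ be generic versions of $G$ on $\Sp^{d-1}$ and of $G(w)-z^2/20$ on $\Sp^d$. If $\eps$ is small enough, and then $\delta$ is small enough, $P^*_\delta$ is joined to $\Sigma(\eps G^*_\delta)$ by an $(N+C)$-stable path.
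\end{lemma}

\begin{proof}
\case{The path}
Fix a definable smooth $\Theta$ with $0\le\Theta''\le1$, $\Theta''=1$ on $[0,0.14]$, and $\Theta=0$ on $[0.18,\infty)$. Put
$$\psi_\lambda(z)=-\tfrac12z^2+(1-\eps/10)\,\lambda^4\,\Theta\bigl((1-|z|)/\lambda^2\bigr).$$
Then $\psi_\lambda''=-\eps/10$ for $|w|\le\lambda/2$, and $\psi_\lambda=-z^2/2$ for $|w|\ge0.6\lambda$.

Define a design $H$ on $\R^d$ by $H=G$ for $|w|\le0.7$, and $H=G^*$, extended homogeneously, for $|w|\ge0.9$. In between, let the function $u\mapsto\rho^{-4}H(\rho u)$ on $\Sp^{d-1}$ run through the designs $s^{-4}G(su)$ with $0.7\le s\le1$, and then on to $G^*$. All these designs are admissible.

After multiplication by $\eps$, the path has three parts.
\begin{enumerate}
\item In $\psi(z)+\eps G(w)$, move $\psi$ linearly from $-\eps z^2/20$ to $\psi_1$.
\item Change $G$ to $H$ on $0.7\le|w|\le1$, moving the restriction to each sphere within the admissible family just described.
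\item Let $\lambda=\beta(\theta)$ decrease from $1$ to $0$ in $\psi_\lambda(z)+\eps\lambda^4H(w/\lambda)$.
\end{enumerate}
The last function is $\Sigma(\eps G^*)$. The filling is carried along. Part (1) is admissible because $G$ is good.

Near a pole $w=0$, put $w=\sigma W$ and $\lambda=\sigma\ell$, and divide by $\sigma^4$. After a change of the parameters $x$, the equations extend smoothly to $\sigma=0$ for $(W,\ell)\neq0$. There they describe the critical points on $\R^d$ of
\begin{equation}\label{model}
-\tfrac18|W|^4+(1-\tfrac{\eps}{10})\ell^4\Theta\Bigl(\frac{|W|^2}{2\ell^2}\Bigr)+\eps\ell^4H(W/\ell)+\tfrac12\tau|W|^2-\langle\xi,W\rangle.
\end{equation}
For $\ell=0$, the two terms containing $\ell$ are replaced by $\eps G^*(W)$. The next argument applies also to \eqref{model}, with $2\tau$ in place of $1-x_z^2$.

\case{Admissibility of parts \textup{(2)} and \textup{(3)}}
We leave out the poles when $\lambda=0$. Fix a large $\Lambda$, independent of $\eps$. Call a critical point \emph{slow} if its multiplier is at most $\Lambda\eps\max(|w|,\lambda)^2$ in absolute value, and \emph{fast} otherwise. Resonant points are slow. The critical points with $|w|\le0.65\lambda$ satisfy (A1) and (A2) because $G$ is good.

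Suppose that some slow point has $|w|\ge0.65\lambda$. The function $1-\psi_\lambda'(z)^2$ equals $|w|^2$ for $|w|\ge0.6\lambda$, and is at most $0.36\lambda^2$ elsewhere. So the $z$-equation gives
\begin{equation}\label{slow}
|w|^2=(1-x_z^2)(1+O(\eps))
\end{equation}
for all slow points. Divide $w$ by $(1-x_z^2)^{1/2}$. As $\eps\to0$, the equations for the slow points converge along subsequences to those of a member of our compact admissible family on $\Sp^{d-1}$. By Lemma~\ref{local}(b) and (c), the slow points satisfy (A1) and (A2) for small $\eps$. Their multiplicities are bounded where $|w|\ge0.9\lambda$.

A fast point with $|w|\ge0.65\lambda$ has $w/|w|=\pm x_w/|x_w|+O(1/\Lambda)$. By the condition on segments, these points meet a bounded number of cells. At such a point the direction of $w$ is a nondegenerate variable. Eliminating it leaves a small perturbation of the equation for the critical points of $-z^2/2-\langle x,\cdot\rangle$ on a circle. This is a trigonometric equation of degree two, or a cubic equation after rescaling at a pole. So the multiplicity is at most $4$.

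\case{Genericity}
Fix $\eps$. Apply the proof of Lemma~\ref{gen} to part (3) on $|w|\le0.95\lambda$, in the variable $w/\lambda$ and with parameter $\lambda\in[0,1]$. The value $\lambda=0$ now stands for \eqref{model} with $\ell=1$. Compactness is available, because for large $(\tau,\xi)$ each cap contains at most one critical point, which is nondegenerate. This adds a term $\lambda^4\Pi(w/\lambda,\lambda)$ with $\Pi$ smooth. Then apply Lemma~\ref{gen} to parts (1) and (2), keeping the ends fixed.

The proof of Lemma~\ref{fill} now applies everywhere except near the poles at $\lambda=0$. There the filled function is $-\frac12(|w|^2+z^2)z^2+\Xi$, where $\Xi$ is $C^2$ and vanishes to order four in $(w,\lambda)$.

\case{Property \textup{(S2)} at a pole}
The limiting Hessian at the pole is scalar. If it is nonzero, there is at most one solution nearby. If it is zero, then $x_z^2=1$, so there is no other resonant orbit by \eqref{slow}. In this case, solving the scalar equations in \eqref{stab} gives
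$$\nabla_w\Xi+\bigl(\tau_\nu-\tfrac12|w|^2+o(|w|^2+\lambda^2)\bigr)w=(1+o(1))\xi'_\nu,\qquad
\theta=\theta'_\nu+o(|w|^2+\lambda^2).$$
Here $\xi_\nu'$ is the $w$-component of $\xi_\nu$, and $\tau_\nu$, $\theta_\nu'$ do not depend on the solution.

Put $\sigma=\beta(\theta_\nu')+|\tau_\nu|^{1/2}+|\xi_\nu'|^{1/3}$. For $|w|\ge\lambda$ we have $|\nabla_w\Xi|\le|w|^3/4$, since $\eps$ is small. Hence all solutions near the pole satisfy $w=O(\sigma)$, and we may assume $\sigma>0$. After rescaling by $\sigma$, the systems converge to that of the perturbed function \eqref{model}, with $\ell+|\tau|^{1/2}+|\xi|^{1/3}=1$.

Lemma~\ref{local} gives at most $N+C$ solutions away from $(W,\ell)=0$. If $\ell=0$ and $W=0$ is critical, then $\xi=0$ and $|\tau|=1$. This point is nondegenerate and contributes one solution.

\case{Property \textup{(S1)} at a pole}
Rescale $w$ and $\lambda$ by $\sigma=|\xi_w|+\lambda$. The equation in (S1) becomes a uniformly nondegenerate system without resonant blocks, and $(W,\ell)$ stays away from $0$. So all derivatives in $(t,\ell)$ are bounded. The system depends on $\ell$ only through terms with a factor $\sigma^2$, and only when $\sigma=O(\lambda)$. Since $\beta^{(j)}(\theta)/\beta(\theta)=O(\theta^{-2j})$, a derivative of order $j\ge1$ in $\theta$ is $O(\lambda^2\theta^{-2j})$. This is bounded and tends to $0$ with $\theta$.
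\end{proof}

\step{5}
We now construct a good design in $m+l+C$ variables whose blocks have size at most $\max(m,l)$.

Put $L_1=2$, $L_2=1$, $L_3=30$. Fix once and for all an arithmetic progression $\alpha_1<\dots<\alpha_k$ with difference $c_0$ that avoids these three numbers and satisfies
$$0.8\le\alpha_1\le0.9,\qquad 30.1\le\alpha_k\le30.2,\qquad c_0\sqrt k\le\tfrac1{100}.$$
The variables are $w=(v,y,b)$ with $y\in\R$ and $b\in\R^l$. The vector $v$ consists of $m$ \emph{movable} coordinates $v_1,\dots,v_m$, three \emph{pins} $e_1,e_2,e_3$, and $k$ \emph{markers}. The pins will make resonances unique. The markers will keep the critical points within a few cells.

Choose positive constants
$$\iota\gg\gamma\gg r_0\gg r_1\gg\eta\gg\omega\gg\zeta,$$
each small in terms of $m$ and the preceding ones. Put $r=|v|$ and $t=\gamma\log(r_0/r)$. For a parameter $h\in[0,2m+2]$ put
$$\hat t=t\beta(t)-(t-h)\beta(t-h),\qquad \hat\omega=\omega+(1-\omega)\beta(\hat t),\qquad \chi=1-\beta(r^2/r_1^2).$$
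Thus $\hat t=0$ for $r\ge r_0$, $\hat t=t$ for $1\le t\le h$, and $\hat t=h$ for $t\ge h+1$. Define
\begin{gather*}
G(v,y,b)=\Gamma(v)-5\chi(r)(3+y)-\tfrac12\zeta y^2,\\
\Gamma(v)=\frac{\hat t\,r^2}{2000m}+\sum_i\bigl(\tfrac12a_i(r)v_i^2+c_i(r)v_i\bigr).
\end{gather*}
The sum runs over all coordinates of $v$, with the following coefficients.
$$\begin{array}{l|l|l}
 & a_i & c_i\\ \hline
\text{movable }v_j & 2-\beta(3(\hat t-m+j)-4)+29\beta(3(\hat t-m-j)-1) & 0\\
e_1 & 2+\zeta\beta(8r-1) & \eta r^2\\
e_j,\ j=2,3 & 2+(L_j-2)\hat\omega & \eta r^2\\
j\text{th marker} & 2+(\alpha_j-2)\hat\omega & c_0\beta(\hat t)\beta(2m+5-t)\,r
\end{array}$$

As $\hat t$ runs through $[1,m+1]$, the coefficients of $v_m,\dots,v_1$ move from $2$ to $1$, one after another. As $\hat t$ runs through $[m+1,2m+1]$, those of $v_1,\dots,v_m$ move from $1$ to $30$. Each move takes the middle third of a unit interval.

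The blocks are $B=b$ and, for $j=1,2,3$, the set $A_j$ of movable coordinates with coefficient $L_j$. The cells are the sets $\{j\le\hat t\le j+1\}$. On each cell only one movable coordinate is ever a scalar, so the definability condition in (A2) holds.

By the choice of constants, the eigenvalues of $D^2\Gamma$ lie in $[\frac12,32]$ on the unit ball. Equation \eqref{lag} reads
\begin{gather}
(a_i(r)-\tau)v_i+c_i(r)=x_i,\qquad T=\tau+g+5U(r)(3+y),\label{veq}\\
-(T+\zeta)y=x_y+5\chi(r),\qquad -Tb=x_b,\label{yeq}
\end{gather}
where $U=-\chi'/r\ge0$ and
$$g=\frac1r\Bigl[\Bigl(\frac{\hat t\,r^2}{2000m}\Bigr)'+\sum_i\bigl(\tfrac12a_i'v_i^2+c_i'v_i\bigr)\Bigr],\qquad |g|\le0.1.$$
The block $A_j$ is resonant when $\tau=L_j$, and $B$ is resonant when $T=0$. For $T>0$ the side condition becomes
\begin{equation}\label{rad}
r^2=\varrho(T)-\frac{(x_y+5\chi(r))^2}{(T+\zeta)^2}-\frac{|x_b|^2}{T^2}.
\end{equation}
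For fixed $r$ the right side is nondecreasing in $T$. By (Z1), its derivative is positive at every solution with $r<\frac12$.

\step{6}
We verify the properties of this design.

\begin{lemma}\label{good}
For $h=2m+2$ the design $G$ is good. If $l=0$, it remains good when $\chi$ is multiplied by a factor in $[0,1]$. If $l=0$ and $\chi$ is replaced by $0$, it is good for all $h\in[0,2m+2]$.
\end{lemma}

\begin{proof}
In all these cases, $A_1$ and $A_2$ are empty where $\chi\neq0$. Fix $x$ and a side condition.

\case{Case 1: resonances of one block $A_j$}
Let $j\in\{2,3\}$, or let $j=1$ and $r\le\frac18$. The equation of the pin $e_j$ is $\eta r^2=x_{e_j}$, and it determines $r^2$. Then \eqref{rad} determines $T$, and \eqref{yeq} determines $y$ and $b$. The coordinates of $v$ outside $A_j\cup\{e_j\}$ have $a_i\neq L_j$, so \eqref{veq} determines them.

Next, $g$ is affine in $e_j$ with slope $2\eta$, so the formula for $T$ determines $e_j$. Finally, $r^2$ determines the squared norm of $A_j$. Each of these steps is nondegenerate. So the resonance is unique and regular.

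In general, $x_{e_1}$ determines $r^2$ at a resonance of $A_1$ up to $\zeta/\eta$. It remains to compare two such resonances with $r\ge\frac1{10}$. There the other pins and the markers are affine functions of $r^2$. Write $\Delta$ for differences. As $\zeta\to0$, the equations for $e_1$ and $T$ give
$$\Delta(r^2)=-\frac\zeta\eta\,\beta(8r-1)(1+o(1))\,\Delta e_1,\qquad \Delta T=2\eta(1+o(1))\,\Delta e_1.$$
If $\Delta e_1>0$, then $\Delta T>0$ and $\Delta(r^2)\le0$, with equality only for $r\le\frac18$. This contradicts \eqref{rad}. So $\Delta e_1=0$ and the two resonances agree. The same computation for the linearized equations proves regularity.

\case{Case 2: resonances of $B$}
For $T=0$ the equations are
$$\nabla\Gamma(v)+Sv=x_v,\qquad S=5U(r)(3+y),\qquad y=-(x_y+5\chi(r))/\zeta.$$
If $x_v=0$, then $v=0$, and the solution is unique and nondegenerate. Otherwise, since $D^2\Gamma\ge\frac12$, the first equation describes a curve along which $dS/dr\le-1/(2r)$. The other two equations give
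$$\frac{dS}{dr}\ge-20|U'|+\frac{25U^2r}{\zeta}$$
on the interval where $|y|\le1$. We have $U'=0$ wherever $U=0$. So for small $\zeta$ the right side exceeds $-1/(2r)$ on all of $(0,1]$. Hence the resonance is unique and regular.

\case{Case 3: resonances of two different blocks}
At resonances of $B$, $A_2$, $A_1$, $A_3$, the multiplier $T$ lies in
$$\{0\},\qquad[0.9,1.1],\qquad[1.9,2.1],\qquad[29.9,\infty),$$
respectively. Suppose that two of them occur, with $T_1<T_2$. Then $\rho_1\le\rho_2\le1$. If $\rho_2<\frac12$, then (Z1) gives $T_2+0.1\le e^{1/4}(T_1+0.1)$, which is false. So $\rho_2\ge\frac12$.

Put $X=|(x_y,x_b)|$. By \eqref{yeq}, a resonance of $A_1$ or $A_2$ implies $X\le2.2$. A resonance of $B$ implies $x_b=0$ and $|X-5\chi|\le\zeta$.

If the upper block is $A_3$, then $X\ge29.9\cdot0.49-5>9$. This contradicts both of these bounds.

Suppose that the blocks are $A_2$ and $A_1$. The first gives $X\le1.2\rho_2$ and $x_{e_2}\le\eta r_0^2$. If the second has $r\le2r_0$, then $X\ge1.9(\rho_2-2r_0)$. If it has $r\ge2r_0$, then $x_{e_2}\ge4\eta r_0^2-\omega$. Both are impossible.

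Finally, suppose that the blocks are $B$ and $A_j$ with $j\le2$. If the resonance of $A_j$ has $r\ge r_0$, then $x_v=O(\eta)$ by \eqref{veq}. The resonance of $B$ then has $r=O(\eta)$, so $\chi>0.9$ and $X>4$, which is impossible.

If instead the resonance of $A_j$ has $r\le r_0$, then $0.4\le X\le2.2$ and $|x_v|\le1$. At the resonance of $B$ we get $0.07\le\chi\le0.5$. Hence $|x_v|\ge Sr\ge10|\chi'(r)|\ge1/(Cr_1)$, again a contradiction. This proves (A1).

\case{The number of cells}
The points with $t\le1$ or $t\ge h$ lie in a bounded number of cells. Let $1\le t\le h$. Freezing $t$ in $\Gamma$ and dropping the terms with $\eta$ gives a function $\Gamma_t$ that is homogeneous of degree two, with $\nabla\Gamma=\nabla\Gamma_t+O(\gamma r)$.

We first solve $\nabla\Gamma_t(v)=Tv$ with $|v|=1$. The marker equations $(\alpha_j-\tau)v_i+c_0=0$ force $|\alpha_j-\tau|\ge c_0$ for all $j$. So $\tau\notin[\alpha_1,\alpha_k]$, and all other coordinates vanish. The equation $\sum_j c_0^2/(\alpha_j-\tau)^2=1$ has exactly two such roots. Therefore
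$$T=T_\pm+\frac t{1000m},$$
where $T_\pm\in[0.7,30.3]$ do not depend on $t$. We now distinguish three ranges.

First let $|x_v|\le\iota r$. By compactness and the choice of $\iota$ and $\gamma$, the multiplier $T$ is within $1/(1000m)$ of $T_\pm+t/(1000m)$. For $0.6\le T\le31$, the right side of \eqref{rad} has derivative at least $1/C$ as long as its value lies in $[0,r_0^2]$. So $T$ is determined up to $Cr_0^2$, and $t$ lies in two intervals of bounded length.

Next let $\iota r\le|x_v|\le r/\iota$. Then $t$ is determined up to $2\gamma\log(1/\iota)\le1$.

Finally let $|x_v|\ge r/\iota$. Then $|T|\ge1000$, and $r$ is within a factor $2$ of $|x_v|/|T|$. If $\rho\ge\frac12$, then $|T|$ is within a factor $C$ of $|x|$. If $\rho<\frac12$, we use (Z2). In both cases $t$ lies in a bounded number of intervals of length $1$.

This proves (A2). The condition on segments holds because $\gamma$ is small.
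\end{proof}

\step{7}
We prove Claim~\ref{claim}. Let $\Phi_0,\dots,\Phi_m$ be a tower of order $N$, and put $k_0=k+4$. For $0\le l\le m$, let $G_l$ be the design of Step~5 with $h=2m+2$. It has $m+l+k_0$ variables.

Fill $B$ with $\Phi_l$. At integer values of $\hat t$, fill a block $A_1$ or $A_3$ of size $j$ with $\Phi_j$, and a block $A_2$ of size $j$ with $-\Phi_j$. In the first third of each unit interval, the block about to lose a coordinate follows the path from $\pm\Phi_j$ to $\pm\Sigma\Phi_{j-1}$. In the last third, the block that gained it follows such a path backwards.

This is a filling. Indeed, coordinates leave $A_1$ downwards and reach $A_3$ from below. They reach $A_2$ from above and leave it upwards, in the reverse order. So the signs at all splitting sets are the required ones.

We now list a good design in each dimension from $2m+k_0$ down to $1$.

\case{Dimensions $2m+k_0$ to $m+k_0$}
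Take $G_m,\dots,G_0$. For $l\ge1$, move the filling of $B$ from $\Phi_l$ to $\Sigma\Phi_{l-1}$. Then split off the last coordinate $z$ of $B$ through the designs $G_{l-1}-\beta(\theta)z^2/20$. These are admissible, because $G_l$ and $G_{l-1}$ are good.

\case{Dimensions $m+k_0$ to $k_0$}
In $G_0$, first scale $\chi$ to zero, and then decrease $h$ to zero. This family is admissible by Lemma~\ref{good}. At its end, $A_1$ is the only block. It has size $m$ everywhere and is filled with $\Phi_m$.

On the sphere we have $r^2=1-y^2$. So the final design is a function $G'$ of the $k_0$ scalars alone. By (A1), $\nabla G'$ is an injective immersion of the unit ball of $\R^{k_0}$.

Let $G_l'$ be the function $G'$ on the unit ball of $\R^{k_0}\times\R^l$, with the block $\R^l$ filled by $\Phi_l$. Its resonances are given by $T=0$ and $\nabla G'=x$, and it has a single cell. So it is good. On the sphere, $G_0$ is joined to $G_m'$. As before, $G_l'$ is joined to $G'_{l-1}-z^2/20$.

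\case{Dimensions below $k_0$}
Take the zero design, without blocks. In these bounded dimensions, linear homotopies between our designs without blocks are admissible.

\smallskip
Write $G^{(j)}$ for the good design in dimension $j$, using $G_0$ for $j=m+k_0$. We have shown that for $j\ge2$, the restriction of $G^{(j)}$ to the sphere is joined to $G^{(j-1)}-z^2/20$ by a filled admissible family. Let $f_{j,\delta}$ be the filling of a generic version of this restriction. By Lemma~\ref{fill}, the set $\{f_{j,\delta}:0<\delta\le\delta_0\}$ is $(N+C)$-stable.

The design $-z^2/2$, with all other coordinates forming one block, is generic. Apply Lemma~\ref{fill} to it, using the paths $\theta f_{j,\delta}$ with $\frac12\le\theta\le2$. We obtain $\eps_0>0$, independent of $\delta$, such that for $\eps\le\eps_0$ the paths $\vartheta\mapsto\Sigma(\vartheta\eps f_{j,\delta})$ are $(N+C)$-stable on compact subintervals of $(0,2]$.

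Choose $\eps\le\eps_0$ small enough for Lemma~\ref{pinch} in all these dimensions, and then choose $\delta$ small enough. By Lemmas \ref{fill}, \ref{gen} and \ref{pinch}, each $\eps f_{j,\delta}$ with $j\ge2$ is joined to $\Sigma(\eps f_{j-1,\delta})$ by an $(N+C)$-stable path. For $j=1$, every smooth path on $\Sp^0$ is $2$-stable. Hence the functions $\eps f_{j,\delta}$ form a tower of height $2m+k_0$ and order $N+C$. This proves Claim~\ref{claim} and Theorem~\ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, \emph{Singularities of Differentiable Maps, Vol.~I}, Birkh\"auser, 1985.
\bibitem{CFG} H. T. Croft, K. J. Falconer, R. K. Guy, \emph{Unsolved Problems in Geometry}, Springer, 1991.
\bibitem{DE} G. Dimitroglou Rizell, J. D. Evans, Lagrangian surplusection phenomena, arXiv:2408.14883.
\bibitem{D} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
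\bibitem{GG} M. Golubitsky, V. Guillemin, \emph{Stable Mappings and Their Singularities}, Springer, 1973.
\bibitem{GP} A. Grebennikov, G. Panina, A note on the concurrent normal conjecture, arXiv:2202.01436.
\bibitem{H1} E. Heil, Existenz eines 6-Normalenpunktes in einem konvexen K\"orper, \emph{Arch. Math.} 32 (1979).
\bibitem{H2} E. Heil, Concurrent normals and critical points under weak smoothness assumptions, \emph{Ann. New York Acad. Sci.} 440 (1985).
\bibitem{HK} D. Hug, Z. Kabluchko, An inclusion-exclusion identity for normal cones of polyhedral sets, \emph{Mathematika} 64 (2018).
\bibitem{MM} Y. Martinez-Maure, On the concurrent normals conjecture for convex bodies, \emph{Mathematika} 68 (2022).
\bibitem{NP} I. Nasonov, G. Panina, On $2n+4$ normals conjecture for convex polytopes in $\R^n$, arXiv:2510.22695.
\bibitem{NPS} I. Nasonov, G. Panina, D. Siersma, Concurrent normals problem for convex polytopes and Euclidean distance degree, arXiv:2406.01773.
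\bibitem{P} J. Pardon, Concurrent normals to convex bodies and spaces of Morse functions, \emph{Math. Ann.} 352 (2012), 55--71.
\bibitem{S} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.
\bibitem{Sp} P. Speissegger, The Pfaffian closure of an o-minimal structure, \emph{J. Reine Angew. Math.} 508 (1999).
\bibitem{T} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\end{thebibliography}

\end{document}
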